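\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\HH}{\mathcal H}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Per}{Per}

\title[Stationary two-phase free boundaries]{Regularity of the free boundary for stationary solutions of the two-phase Bernoulli problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an Allard-type theorem for the two-phase Bernoulli problem in every dimension. Near any point where both phases of a Lipschitz critical point grow linearly, the free boundary consists of two ordered $C^{1,\eta}$ graphs, for every $\eta<1/2$. We assume no minimality, stability or viscosity condition, and the first variation need only be bounded. This contains the regularity theorem of De Philippis, Spolaor and Velichkov for minimizers. We deduce a Liouville theorem, and a sheeting theorem for stationary one-phase solutions.
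\end{abstract}
\maketitle

\section{Introduction}

Fix $\lambda_+,\lambda_->0$ and an open set $D\subset\R^d$, $d\ge2$. For $u:D\to\R$, write $\Omega_u^\pm=\{\pm u>0\}$ and $u^\pm=\max\{\pm u,0\}$. The two-phase Bernoulli functional is
\[
J(u,D)=\int_D\big(|\nabla u|^2+\Lambda_u\big)\,dx,\qquad
\Lambda_u:=\lambda_+^2\one_{\Omega_u^+}+\lambda_-^2\one_{\Omega_u^-}.
\]
This paper is about its critical points. The first variation of $J$ under deformations of the domain is expressed by the tensor
\[
T_u:=2\nabla u\otimes\nabla u-\big(|\nabla u|^2+\Lambda_u\big)\mathrm{Id}.
\]

\begin{definition}\label{d:stat}
Let $K\ge0$. A Lipschitz function $u:D\to\R$ is \emph{$K$-stationary} if
\begin{enumerate}
\item[(a)] $\Delta u=f$ in $\{u\neq0\}$, for some $f\in C(D)$ with $|f|\le K$;
\item[(b)] $\big|\int T_u:DX\big|\le K\int|X|$ for every $X\in C_c^\infty(D;\R^d)$.
\end{enumerate}
When $K=0$ we say that $u$ is \emph{stationary}.
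\end{definition}

For $K=0$, condition (b) says that $t\mapsto J(u\circ(\mathrm{id}+tX),D)$ has zero derivative at $t=0$. Allowing $K>0$ covers the critical points of $J(u,D)+\int_DF(u)$ with $F\in C^1$, and in particular eigenvalue problems. Our main result is the following.

\begin{theorem}[Regularity around two-phase points]\label{t:main}
Let $u$ be $K$-stationary in $D$. Let $x_0\in D$ be a point with $u(x_0)=0$ at which both phases grow linearly, in the sense that
\begin{equation}\label{e:growth}
\limsup_{r\to0}\ \frac1r\min\Big\{\sup_{B_r(x_0)}u^+,\ \sup_{B_r(x_0)}u^-\Big\}>0 .
\end{equation}
Then, for every $\eta\in(0,1/2)$, the boundaries $\de\Omega_u^+$ and $\de\Omega_u^-$ are $C^{1,\eta}$ graphs in a neighborhood of $x_0$, and $u$ is $C^{1,\eta}$ up to the boundary in each phase.
\end{theorem}

Local minimizers of $J$ are stationary, and they satisfy \eqref{e:growth} at every point of $\de\Omega_u^+\cap\de\Omega_u^-$ by non-degeneracy \cite{ACF}. Hence Theorem~\ref{t:main} contains the main theorem of \cite{DSV}.

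We derive it from a quantitative statement. A \emph{two-plane solution} is a function
\[
H(x)=\alpha(x\cdot e)^+-\beta(x\cdot e)^-,\qquad |e|=1,\quad \alpha,\beta>0,\quad \alpha^2-\beta^2=\lambda_+^2-\lambda_-^2 .
\]
We do not ask that $\alpha\ge\lambda_+$. For $m\in(0,1)$, let $\PP_m$ be the set of two-plane solutions with $\alpha,\beta\in[m,1/m]$. We write $x=(x',x_d)$.

\begin{theorem}[$\eps$-regularity]\label{t:eps}
Given $L>0$, $m\in(0,1)$ and $\eta\in(0,1/2)$, there are $\eps_0,C>0$, depending also on $d$ and $\lambda_\pm$, with the following property. Let $u$ be $K$-stationary and $L$-Lipschitz in $B_1$, let $H\in\PP_m$ have direction $e_d$, and suppose that
\[
\eps:=\|u-H\|_{L^\infty(B_1)}+K^\eta\le\eps_0 .
\]
Then there are functions $\phi_-\le\phi_+$ such that, in $Q=\{|x'|<\frac14,\ |x_d|<\frac14\}$,
\[
\Omega_u^+=\{x_d>\phi_+(x')\},\qquad \Omega_u^-=\{x_d<\phi_-(x')\},
\]
\[
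\|\phi_\pm\|_{C^{1,\eta}}+\|\nabla u-\alpha e_d\|_{C^{0,\eta}(\Omega_u^+\cap Q)}+\|\nabla u-\beta e_d\|_{C^{0,\eta}(\Omega_u^-\cap Q)}\le C\eps .
\]
On the free boundaries, $|\nabla u^\pm|=\lambda_\pm$ where $\phi_-<\phi_+$, and $|\nabla u^+|^2-|\nabla u^-|^2=\lambda_+^2-\lambda_-^2$ where $\phi_-=\phi_+$. If $|\alpha-\lambda_+|>C\eps$, then $\phi_-\equiv\phi_+$.
\end{theorem}

A first consequence is a classification of entire solutions.

\begin{corollary}[Liouville theorem]\label{c:liou}
Let $u$ be stationary and globally Lipschitz in $\R^d$, and assume that \eqref{e:growth} holds with $r\to\infty$ in place of $r\to0$. Then
\[
u(x)=\alpha(x\cdot e-a)^+-\beta(x\cdot e-b)^-,
\]
where $\alpha,\beta,e$ are the parameters of a two-plane solution and $a\ge b$. If $a>b$, then $\alpha=\lambda_+$ and $\beta=\lambda_-$.
\end{corollary}

The second concerns the one-phase problem. It says that a neck joining the two sides is the only obstruction to regularity near a two-sided plane.

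\begin{corollary}[Sheeting for the one-phase problem]\label{c:sheet}
Given $L,\alpha>0$ and $\eta\in(0,1/2)$, there is $\eps_0>0$ with the following property. Let $u\ge0$ be stationary and $L$-Lipschitz in $B_1$, with $\|u-\alpha|x_d|\|_{L^\infty(B_1)}\le\eps_0$. Then either the points $\pm e_d/2$ lie in the same component of $\{u>0\}$, or $\{u=0\}\cap Q=\{\phi_-\le x_d\le\phi_+\}$ for two $C^{1,\eta}$ functions $\phi_-\le\phi_+$.
\end{corollary}

\subsection{Regularity of minimizers and of critical points}
Minimizers of $J$ were first studied by Alt and Caffarelli \cite{AC} in the one-phase case, and by Alt, Caffarelli and Friedman \cite{ACF} in the two-phase case. When the two phases fill the domain, the free boundary is covered by the viscosity theory of Caffarelli \cite{Caf} and of De Silva, Ferrari and Salsa \cite{DS,DFS}. For the functional $J$ the phases may separate. Regularity at the points where they do so was proved for minimizers by Spolaor and Velichkov \cite{SV} in the plane, and by De Philippis, Spolaor and Velichkov \cite{DSV} in all dimensions. The set of such points is studied in \cite{DSV2,FSV1,FSV2}.

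Much less is known without minimality. Weiss \cite{W} proved his monotonicity formula for weak solutions. Kriventsov and Weiss \cite{KW} obtained compactness and rectifiability for stationary one-phase solutions; as in Definition~\ref{d:stat}, Lipschitz continuity is part of their hypotheses. In the plane, with $\lambda_+=\lambda_-$ and $K=0$, this hypothesis is automatic by work of De Philippis, Hirsch and Nahon \cite{DHN}; see also \cite{R} on the regularity of the function $u$. Jerison and Kamburov \cite{JK} described classical planar one-phase solutions under a topological assumption. We know of no earlier regularity theorem for stationary solutions at points where the phases separate.

Theorem~\ref{t:eps} plays for $J$ the role that Allard's theorem \cite{All} plays for the area. Since two sheets are involved, its closest relatives are the theorems on stationary varifolds near planes of higher multiplicity \cite{Wic,BMW}.

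\subsection{Branching points of stationary solutions}
A minimizer satisfies
\begin{equation}\label{e:ineq}
|\nabla u^\pm|\ge\lambda_\pm\qquad\text{on }\de\Omega_u^+\cap\de\Omega_u^- .
\end{equation}
This inequality underlies the barrier arguments of \cite{DSV}, and it is the reason why the linearized problem there is a thin obstacle problem. It fails for stationary solutions, even near a branching point.

To see this, take $d=2$, $\lambda_\pm=1$ and $n\in\{1,2\}$. Following the conformal method of \cite{DSV2}, define, for $\zeta$ in a small upper half-disc,
\[
z(\zeta)=\int_0^\zeta\exp\big(is^{n-1/2}\big)\,ds,\qquad u(z(\zeta))=\operatorname{Im}\zeta .
\]
The positive $\zeta$-axis is mapped to a curve $x_2\sim c\,x_1^{n+1/2}$, on which $|\nabla u|=1$. The negative axis is mapped into itself, and there $|\nabla u|=\exp((-1)^{n+1}|\zeta|^{n-1/2})$. Set $u=0$ between the curve and the axis, and reflect oddly in $x_2$. The result is stationary near $0$. For $n=2$ it violates \eqref{e:ineq}. For $n=1$ it shows that Theorem~\ref{t:main} is false for every $\eta>1/2$.

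Some growth assumption is necessary, as $u=x_1x_2$ is stationary when $\lambda_+=\lambda_-$. The change of sign is necessary as well: the double hairpins of \cite{HHP} can be rescaled to converge to $|x_2|$, and they realize the first alternative of Corollary~\ref{c:sheet}. We do not treat here the points where \eqref{e:growth} fails, the endpoint $\eta=1/2$, or the size of the branching set.

\subsection{Flatness decay at points of high density}
In place of the two-phase points we work with the set $\G_u$ of zeros of $u$ whose Weiss density is at least that of a two-plane solution. The use of a monotonicity formula at points of high density to control a linearization comes from Simon \cite{Sim} and Wickramasekera \cite{Wic}. The proof has three steps.

\smallskip\noindent\emph{Separation.} In a ball where $u$ is flat and which does not meet $\G_u$, each phase solves a one-phase problem by itself. This is not known in advance, since the phases could touch at degenerate points. We prove it by treating the phase with the larger weight first.

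\smallskip\noindent\emph{Compactness.} If $u$ is $\eps$-flat, its Weiss energy exceeds the two-plane value by at most $C\eps^2$. This holds whatever the sign of $\alpha-\lambda_+$. Around points of $\G_u$ the flatness then grows at most like $\eps\sqrt{\log(1/r)}$. Together with separation, this gives uniform and strong $H^1$ convergence of the linearizing sequence, with no Harnack inequality.

\smallskip\noindent\emph{The linearized problem.} The gap between the phases converges to a function that is nonnegative on a hyperplane and stationary for the Dirichlet energy. Its Laplacian has no sign, so it need not solve the thin obstacle problem. We show that it nevertheless has an expansion of order $3/2$.

\subsection*{Structure of the paper}
Section~\ref{s:basic} contains the basic properties of stationary solutions and the separation lemma. Flatness decay is proved in Section~\ref{s:decay}, and the results above in Section~\ref{s:main}. The one-phase estimates are in Appendix~\ref{a:sep}, and the regularity of the linearized problem is in Appendix~\ref{a:lin}.

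\section{Basic properties of stationary solutions}\label{s:basic}

Replacing $u$ by $-u$, we assume that $\lambda_+\ge\lambda_-$. From now on $u$ is $K$-stationary and $L$-Lipschitz, with $K\le1$. Constants depend only on $d,\lambda_\pm,L,m,\eta$ unless we say otherwise. The rescaling $u_{y,r}(x)=u(y+rx)/r$ is $rK$-stationary. By approximation, Definition~\ref{d:stat}(b) holds for compactly supported Lipschitz fields.

\subsection{Bounded variation and monotonicity}
Testing the equation with $\varphi\min\{u^\pm/t,1\}$ and letting $t\to0$ shows that
\[
\mu^\pm:=\Delta u^\pm\mp f\one_{\Omega_u^\pm}
\]
are nonnegative measures, carried by $\de\Omega_u^\pm$. Therefore
\begin{equation}\label{e:outer}
\int\nabla u^\pm\cdot\nabla(\varphi u^\pm)=\mp\int f\varphi u^\pm\qquad\text{for }\varphi\in C^{0,1}_c(D).
\end{equation}
The Lipschitz bound gives $\mu^\pm(B_r)\le Cr^{d-1}$ whenever $r\le1$ and $B_{2r}\subset D$. In particular, a uniformly convergent sequence of such solutions converges strongly in $H^1_{\rm loc}$.

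The next bound is the two-phase form of an estimate in \cite{KW}.

\begin{lemma}\label{l:bv}
If $r\le1$ and $B_{2r}\subset D$, then $|D\Lambda_u|(B_r)\le Cr^{d-1}$.
\end{lemma}

\begin{proof}
For a mollification $u_\tau$ of $u$,
\[
\dv\big(2\nabla u_\tau\otimes\nabla u_\tau-|\nabla u_\tau|^2\mathrm{Id}\big)=2\Delta u_\tau\nabla u_\tau .
\]
Letting $\tau\to0$ and using Definition~\ref{d:stat}(b), we get $|D\Lambda_u|\le2L|\Delta u|+K\,dx$.
\end{proof}

At a zero $y$ of $u$, consider the Weiss energy \cite{W}
\[
W(y,r)=r^{-d}\int_{B_r(y)}\big(|\nabla u|^2+\Lambda_u\big)-r^{-d-1}\int_{\de B_r(y)}u^2 .
\]
Radial fields in Definition~\ref{d:stat}(b), together with \eqref{e:outer}, give
\begin{equation}\label{e:weiss}
\de_rW(y,r)=2r\,\|\de_ru_{y,r}\|^2_{L^2(\de B_1)}+O(K).
\end{equation}
So the density $\theta(y):=W(y,0^+)$ exists and is upper semicontinuous on $\{u=0\}$. We set
\[
\theta_0:=\tfrac12(\lambda_+^2+\lambda_-^2)|B_1|,\qquad
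\G_u:=\{y\in D:\ u(y)=0,\ \theta(y)\ge\theta_0\}.
\]
The set $\G_u$ is closed in $D$.

\subsection{Blow-up sequences and blow-up limits}
Let $u(y)=0$ and $r_k\to0$. Along a subsequence, $u_{y,r_k}\to U$ locally uniformly and in $H^1_{\rm loc}$. By Lemma~\ref{l:bv} we may also assume that $\Lambda_u(y+r_k\,\cdot)\to\Lambda$ in $L^1_{\rm loc}$. We call $(U,\Lambda)$ a \emph{blow-up} at $y$. The function $\Lambda$ takes values in $\{0,\lambda_-^2,\lambda_+^2\}$ and equals $\lambda_\pm^2$ on $\{\pm U>0\}$. The function $U$ is harmonic in $\{U\ne0\}$, and
\begin{equation}\label{e:div}
\dv\big(2\nabla U\otimes\nabla U-(|\nabla U|^2+\Lambda)\mathrm{Id}\big)=0 .
\end{equation}
By \eqref{e:weiss}, $U$ is one-homogeneous. Hence $\int_{B_1}|\nabla U|^2=\int_{\de B_1}U^2$ and
\begin{equation}\label{e:dens}
\theta(y)=\int_{B_1}\Lambda .
\end{equation}

\begin{lemma}[One-dimensional blow-ups]\label{l:blow}
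Let $(U,\Lambda)$ be a blow-up.
\begin{enumerate}
\item[(i)] Suppose that a component of $\{U\ne0\}$ contains, or is contained in, a half-space bounded by a hyperplane $\Pi\ni0$. Then on each side of $\Pi$ the function $U$ is a multiple of $\dist(\cdot,\Pi)$ and $\Lambda$ is constant. Moreover $|\nabla U|^2-\Lambda$ has the same value on the two sides.
\item[(ii)] If $U$ changes sign, it is a two-plane solution.
\end{enumerate}
\end{lemma}

\begin{proof}
On each component of $\{U\neq0\}\cap\de B_1$, the function $|U|$ is a first Dirichlet eigenfunction with eigenvalue $d-1$. This is also the first eigenvalue of a hemisphere. If one of these two domains contains the other, the eigenfunction of the smaller one minimizes the Rayleigh quotient in the larger one, so the domains coincide. Thus the component in (i) is a half-space. For the same reason, the opposite half-space is either a component or a subset of $\{U=0\}$. The remaining claims of (i) follow from \eqref{e:div}.

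For (ii) we argue as in \cite[Lemma 2.2]{DSV}. Choose $c>0$ such that $U^+-cU^-$ has zero mean on $\de B_1$. Its Rayleigh quotient on the sphere is $d-1$, so it is linear. Now apply (i).
\end{proof}

\subsection{Optimality conditions away from $\G_u$}
We use the viscosity formulation of \cite{DS}. The function $u^+$ satisfies $|\nabla u^+|=\lambda_+$ on $\de\Omega_u^+$ \emph{in the viscosity sense} if the following holds. Whenever $\varphi\in C^2$ and $\varphi^+$ touches $u^+$ from below (above) at $y\in\de\Omega_u^+$, with $\nabla\varphi(y)\ne0$, we have $|\nabla\varphi(y)|\le\lambda_+$ (respectively $\ge\lambda_+$).

\begin{lemma}[The heavier phase is a one-phase solution]\label{l:visc}
If $\G_u=\emptyset$, then $|\nabla u^+|=\lambda_+$ on $\de\Omega_u^+\cap D$ in the viscosity sense.
\end{lemma}

\begin{proof}
Since $\lambda_+\ge\lambda_-$, the assumption and \eqref{e:dens} imply the following.
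\begin{equation}\tag{$*$}\label{e:star}
\parbox{0.85\textwidth}{If a blow-up has $\Lambda=\lambda_+^2$ on one side of a hyperplane through $0$, and $\Lambda$ is constant on the other side, then that constant is $0$.}
\end{equation}

\emph{Step 1: perimeter.} At $\HH^{d-1}$-almost every point, the $BV$ function $\Lambda_u$ is approximately continuous or has an approximate jump \cite[Theorem 3.78]{AFP}. Let $y$ be such a point in the essential boundary of $\Omega_u^+$. Then $u(y)=0$, and the limit $\Lambda$ at $y$ is constant on each side of a hyperplane. One of its values is $\lambda_+^2$, since $\Omega_u^+$ has positive upper density at $y$. By \eqref{e:star}, the other is $0$.

The set of such jump points has locally finite $\HH^{d-1}$ measure. So $\Omega_u^+$ has locally finite perimeter, by Federer's criterion \cite[4.5.11]{Fed}. At such a point of the reduced boundary, every blow-up $U$ vanishes on one half-space and is nonnegative on the other. It is not identically zero, by \eqref{e:div}. Lemma~\ref{l:blow}(i) gives $U=\lambda_+(x\cdot e)^+$. Hence the $(d-1)$-density of $\mu^+$ at these points is $\lambda_+$, and
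\begin{equation}\label{e:per}
\mu^+\ge\lambda_+\Per(\Omega_u^+;\cdot\,).
\end{equation}

\emph{Step 2: density.} Let $y\in\de\Omega_u^+$ and $V(r)=|\Omega_u^+\cap B_r(y)|>0$. For almost every $r$, the divergence theorem gives $\mu^+(B_r(y))\le LV'(r)+V(r)$. By \eqref{e:per} and the isoperimetric inequality,
\[
V^{1-1/d}\le C(V'+V).
\]
Therefore $V(r)\ge cr^d$ for small $r$.

\emph{Step 3: test functions.} If $\varphi^+$ touches $u^+$ from below at $y$, any blow-up satisfies $U\ge\nabla\varphi(y)\cdot x$ on the half-space where the right side is positive. By Lemma~\ref{l:blow}(i) and \eqref{e:star}, $U$ has slope $\lambda_+$ there. So $|\nabla\varphi(y)|\le\lambda_+$.

If $\varphi^+$ touches from above, the complement of $\Omega_u^+$ has lower density at least $1/2$ at $y$. Step 2, the relative isoperimetric inequality and \eqref{e:per} give $\mu^+(B_r(y))\ge cr^{d-1}$. So any blow-up has $U^+\not\equiv0$, and also $U^+\le(\nabla\varphi(y)\cdot x)^+$. Again Lemma~\ref{l:blow}(i) and \eqref{e:star} show that $U^+$ has slope $\lambda_+$. So $|\nabla\varphi(y)|\ge\lambda_+$.
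\end{proof}

For a two-plane solution $H$ we write
\[
\sigma_+=\alpha,\qquad\sigma_-=\beta,\qquad q=\alpha^2-\lambda_+^2=\beta^2-\lambda_-^2 .
\]
The following consequence of Lemma~\ref{l:visc} is proved in Appendix~\ref{a:sep}. The norm in it includes the Lipschitz seminorm.

\begin{lemma}[Separation]\label{l:sep}
There are $\bar\eps,c,C>0$ such that the following holds. Suppose that $\G_u\cap B_1=\emptyset$, $H\in\PP_m$, $z\in\R^d$, and
\[
\|u-H(\cdot-z)\|_{L^2(B_1)}+K\le\eps\le\bar\eps .
\]
Then
\[
\big\|u-\sigma_\pm(x-z)\cdot e\big\|_{C^{1,1/2}(\overline{\Omega_u^\pm}\cap B_c)}\le C\eps .
\]
If $z=0$, then also $|q|\le C\eps$, and $\de\Omega_u^\pm\cap B_c$ are $C^1$ graphs on which $|\nabla u^\pm|=\lambda_\pm$.
\end{lemma}

\section{Flatness decay}\label{s:decay}

The aim of this section is the following theorem.

\begin{theorem}[Flatness decay]\label{t:decay}
For $\eta\in(0,1/2)$ there are $\eps_1,\rho_0>0$ such that the following holds. Suppose that $0\in\G_u$, $H\in\PP_m$, and
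\[
\|u-H\|_{L^\infty(B_1)}\le\eps\le\eps_1,\qquad K\le\eps^{1/\eta}.
\]
Then there are $\rho\in[\rho_0,1/4]$ and a two-plane solution $H'$ with
\[
\|u_{0,\rho}-H'\|_{L^\infty(B_1)}\le\rho^\eta\eps .
\]
\end{theorem}

We will argue by contradiction, so we study sequences. Let $u_k$ be $K_k$-stationary and $L$-Lipschitz in $B_1$, and let $H_k\in\PP_m$ have direction $e_d$ and slopes $\sigma_{\pm,k}\to\sigma_\pm$. Assume that
\begin{equation}\label{e:seq}
0\in\G_{u_k},\qquad\|u_k-H_k\|_{L^\infty(B_1)}\le\eps_k\to0,\qquad K_k=o(\eps_k^2).
\end{equation}
Put $B=B_{1/8}$, $B^\pm=B\cap\{\pm x_d>0\}$ and $B'=B\cap\{x_d=0\}$. The linearizing sequence is
\[
v_k^\pm:=\frac{u_k-\sigma_{\pm,k}\,x_d}{\sigma_{\pm,k}\,\eps_k}\qquad\text{on }\overline{\Omega_{u_k}^\pm}.
\]

\begin{lemma}[Compactness]\label{l:comp}
Along a subsequence there are harmonic functions $v_\pm\in H^1(B^\pm)$, H\"older continuous up to $B'$ with every exponent less than one, such that:
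\begin{enumerate}
\item[(i)] $v_k^\pm(x_k)\to v_\pm(x)$ whenever $x_k\in\overline{\Omega_{u_k}^\pm}$ and $x_k\to x\in B$;
\item[(ii)] $\one_{\Omega_{u_k}^\pm}\nabla v_k^\pm\to\one_{B^\pm}\nabla v_\pm$ strongly in $L^2(B)$;
\item[(iii)] $v_\pm(0)=0$ and $v_+\le v_-$ on $B'$, with equality at every cluster point of a sequence $y_k\in\G_{u_k}$.
\end{enumerate}
\end{lemma}

As in \cite[Appendix B]{DSV}, we split the limit into a mean and a gap. Both are even in $x_d$, and for $x_d\ge0$ they are
\[
\bar v(x)=\frac{\sigma_+^2v_+(x',x_d)+\sigma_-^2v_-(x',-x_d)}{\sigma_+^2+\sigma_-^2},\qquad
g(x)=v_-(x',-x_d)-v_+(x',x_d).
\]
For a ball centered on $\{x_d=0\}$, let $\M$ be the class of functions $g\in H^1_{\rm loc}$, even in $x_d$ and locally H\"older continuous with every exponent less than one, such that:
\begin{enumerate}
\item[(M1)] $g\ge0$ on $\{x_d=0\}$, and $g$ is harmonic outside $\{x_d=0,\ g=0\}$;
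\item[(M2)] $\int\big(2\,\de_ig\,\nabla g\cdot\nabla\zeta-|\nabla g|^2\de_i\zeta\big)=0$ for $i<d$ and every $\zeta\in C_c^\infty$ even in $x_d$.
\end{enumerate}

\begin{lemma}[The linearized problem]\label{l:lin}
Assume that either $q_k=0$ for all $k$, or $|q_k|/\eps_k\to\infty$. Then $\bar v$ is harmonic in $B$, and $g\in\M$.
\end{lemma}

\begin{lemma}[Regularity for the linearized problem]\label{l:reg}
If $g\in\M$ and $g(0)=0$, then $g(x)=p|x_d|+O(|x|^{3/2})$ for some $p\in\R$.
\end{lemma}

Lemma~\ref{l:reg} is proved in Appendix~\ref{a:lin}.

\subsection{Compactness of the linearizing sequence}
We drop the index $k$. Let $Z=\{u=0\}$. On $\Omega_u^\pm$ set $\sigma=\sigma_\pm$ and $w=u-\sigma x_d$. On $Z$ we read $\sigma$, $w$ and $\nabla w$ as zero. Note that $\sigma u=\alpha u^+-\beta u^-$ is Lipschitz.

Flatness gives $|w|\le C\eps$. It also shows that $u$ has the sign of $x_d$ outside a slab $\{|x_d|\le C_0\eps\}$. Expanding $\nabla u=\sigma e_d+\nabla w$ in each phase, we find that almost everywhere
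\begin{align}
|\nabla u|^2+\Lambda_u&=|\nabla w|^2+q\one_Z-q+2\de_d(\sigma u),\label{e:alg1}\\
T_ue_d&=2\sigma\nabla w+2\de_dw\,\nabla w-\big(|\nabla w|^2+q\one_Z\big)e_d+qe_d.\label{e:alg2}
\end{align}

The next lemma is the counterpart of Allard's estimate of the tilt by the height. When $q<0$, the quantity $|\nabla w|^2+q\one_Z$ has no sign and cannot absorb error terms. The proof uses only the tangential gradient $\nabla'w$ for that purpose.

\begin{lemma}[The Weiss excess is quadratic]\label{l:excess}
If $y\in B_{1/4}$ and $u(y)=0$, then $W(y,1/2)\le\theta_0+C\eps^2$.
\end{lemma}

\begin{proof}
Since $|y_d|\le C\eps$, we may translate $y$ to the origin and assume $\|u-H\|_{L^\infty(B_{3/4})}\le C\eps$. We first claim that
\begin{equation}\label{e:weight}
\int_{B_{2/3}}|x_d|\big(|\nabla w|^2+\one_Z\big)\le C\eps^2 .
\end{equation}
In $\{|x_d|\le2C_0\eps\}$ this follows from the Lipschitz bound. In $\{|x_d|>C_0\eps\}$ we have $\Delta(w^2)=2|\nabla w|^2+2wf$. Multiplying by $|x_d|-C_0\eps$ times a cutoff and applying Green's formula bounds the remaining part.

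Let $\varphi=\xi(|x|)^2$, where $\xi$ is smooth and nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac23,\infty)$. Test Definition~\ref{d:stat}(b) with $X=\varphi x_de_d$ and use \eqref{e:alg2}. In each phase $\sigma x_d=u-w$. Also $\int\nabla w\cdot\nabla(\varphi u)=O(K)$, by \eqref{e:outer} and $\int\de_d(\varphi u^\pm)=0$. Hence
\[
\int2\sigma\nabla w\cdot\nabla(\varphi x_d)=-2\int\varphi|\nabla w|^2-2\int w\nabla w\cdot\nabla\varphi+O(K).
\]
The terms containing $x_d\nabla\varphi$ that come from the rest of \eqref{e:alg2} are controlled by \eqref{e:weight}. We obtain
\[
\int\varphi\big(|\nabla w|^2+q\one_Z+2|\nabla'w|^2\big)\le-2\int w\nabla w\cdot\nabla\varphi+C\eps^2 .
\]
Now $2|w\nabla'w\cdot\nabla'\varphi|\le2\varphi|\nabla'w|^2+C\eps^2$. Since $|\de_d\varphi|\le C|x_d|$, we also have $|w\,\de_dw\,\de_d\varphi|\le C\eps^2+Cx_d^2|\nabla w|^2$. Using \eqref{e:weight} again,
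\begin{equation}\label{e:cacc}
\int\varphi\big(|\nabla w|^2+q\one_Z\big)\le C\eps^2 .
\end{equation}

By \eqref{e:alg1},
\[
r^dW(0,r)=\int_{B_r}\big(|\nabla w|^2+q\one_Z\big)-q|B_r|+\frac1r\int_{\de B_r}\big(2\sigma ux_d-u^2\big).
\]
Pointwise, $2\sigma ux_d-u^2\le H^2$. Moreover $\frac1r\int_{\de B_r}H^2-q|B_r|=\theta_0r^d$. Therefore
\[
r^d\big(W(0,r)-\theta_0\big)\le\int_{B_r}\big(|\nabla w|^2+q\one_Z\big).
\]
Multiply by $-(\xi^2)'(r)$, integrate in $r$, and conclude by \eqref{e:cacc} and \eqref{e:weiss}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:comp}]
Write $\ell(r)=\sqrt{\log(1/r)}$ and fix $\gamma\in(0,1)$. Constants in this proof may depend on $\gamma$.

\emph{Step 1: estimates at points of $\G_u$.} Let $y\in\G_u\cap B_{1/4}$. Since $\theta(y)\ge\theta_0$, Lemma~\ref{l:excess} and \eqref{e:weiss} give
\[
\int_0^{1/2}r\,\|\de_ru_{y,r}\|_{L^2(\de B_1)}^2\,dr\le C\eps^2 .
\]
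By the Cauchy--Schwarz inequality, $\|u_{y,r}-H\|_{L^2(\de B_1)}\le C\eps\ell(r)$ for $r\le1/2$. Integrating over spheres,
\begin{equation}\label{e:log}
\|u_{y,r}-H\|_{L^2(B_1)}\le C\eps\,\ell(r)\qquad(0<r\le1/2).
\end{equation}
Let $\tilde y$ be another such point and $r=|y-\tilde y|$. On $B_r(y)$, both $H(\cdot-y)$ and $H(\cdot-\tilde y)$ approximate $u$, and they differ by at least $m|y_d-\tilde y_d|$. This gives, for $r\le1/4$,
\begin{equation}\label{e:pair}
|y_d-\tilde y_d|\le C\eps\,r\,\ell(r).
\end{equation}
For larger $r$ the same bound follows from $|y_d|+|\tilde y_d|\le C\eps$.

\emph{Step 2: estimates at all points.} Let $x\in\overline{\Omega_u^\pm}\cap B$ and $\delta=\delta(x)=\dist(x,\G_u)$. Let $y\in\G_u$ be a nearest point. As $0\in\G_u$, we have $\delta<1/8$ and $y\in B_{1/4}$.

If $\delta\ge\eps^3$, then $\eps\ell(\delta)$ is small. By \eqref{e:log}, Lemma~\ref{l:sep} applies in $B_\delta(x)$ after rescaling. It yields
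\begin{equation}\label{e:point}
\Big|v^\pm(x)+\frac{y_d}\eps\Big|\le C\delta\,\ell(\delta),\qquad
\operatorname{Lip}\big(v^\pm;\overline{\Omega_u^\pm}\cap B_{c\delta}(x)\big)\le C\ell(\delta).
\end{equation}
If $\delta<\eps^3$, the Lipschitz continuity of $u$ gives $|v^\pm(x)+y_d/\eps|\le C\eps^2$. Together with \eqref{e:pair}, we obtain for \emph{every} $y\in\G_u\cap B_{1/4}$
\begin{equation}\label{e:hold1}
\Big|v^\pm(x)+\frac{y_d}\eps\Big|\le C\big(|x-y|^\gamma+\eps\big).
\end{equation}
It follows that
\begin{equation}\label{e:hold2}
|v^\pm(x)-v^\pm(\tilde x)|\le C\big(|x-\tilde x|^\gamma+\eps\big)\qquad\text{for }x,\tilde x\in\overline{\Omega_u^\pm}\cap B .
\end{equation}
Indeed, if $\delta(x)\ge\eps^3$ and $|x-\tilde x|<c\delta(x)$, use the Lipschitz bound in \eqref{e:point}. Otherwise use \eqref{e:hold1} at both points, with $y$ nearest to $x$.

The functions $v_k^\pm$ are bounded. By \eqref{e:hold2} and the Arzel\`a--Ascoli argument, a subsequence satisfies (i), with H\"older continuous limits. Away from $B'$ we have $\Delta v_k^\pm\to0$ uniformly. So the limits are harmonic, and the convergence is locally $C^1$ in $B^\pm$.

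\emph{Step 3: the energy does not concentrate.} By \eqref{e:pair}, the set $\{\delta<\eps^3\}\cap B$ meets each vertical line in a set of diameter at most $C\eps^3$. Its measure is thus at most $C\eps^3$, and $|\nabla w|\le C$ on it. Outside this set, $|\nabla w|\le C\eps\ell(\delta)$ by \eqref{e:point}. Moreover $\delta\ge|x_d|/2$ where $|x_d|\ge2C_0\eps$. Hence, for $t<1/8$,
\[
\eps^{-2}\int_{B\cap\{|x_d|<t\}}|\nabla w|^2\le Ct\log(1/t)+C\eps\log(1/\eps).
\]
This proves (ii).

\emph{Step 4: ordering.} On the vertical line through $(x',0)\in B'$, let $t^+$ be the supremum of the heights where $u\le0$, and $t^-$ the infimum of those where $u\ge0$. Then $t^-\le t^+$, the point $(x',t^\pm)$ lies in $\de\Omega_u^\pm$, and $v^\pm(x',t^\pm)=-t^\pm/\eps$. By (i), $v_+\le v_-$ on $B'$. The other claims in (iii) follow from \eqref{e:hold1}.
\end{proof}

\subsection{The linearized problem: proof of Lemma~\ref{l:lin}}
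Let $\zeta\in C_c^\infty(B)$ be even in $x_d$. Test Definition~\ref{d:stat}(b) with $\zeta e_d$ and use \eqref{e:alg2}. By Lemma~\ref{l:comp}(ii), $\int_B|\nabla w|^2=O(\eps^2)$. Also $\int_Z|\de_d\zeta|=O(\eps^2)$, since $Z$ lies in the slab. Dividing by $\eps$ and passing to the limit,
\[
\sigma_+^2\int_{B^+}\nabla v_+\cdot\nabla\zeta+\sigma_-^2\int_{B^-}\nabla v_-\cdot\nabla\zeta=0 .
\]
Thus $\bar v$ is harmonic in $B$.

Suppose that $g(z)>0$ at some $z\in B'$. By Lemma~\ref{l:comp}(iii), a fixed ball around $z$ is disjoint from $\G_{u_k}$ for large $k$. Lemma~\ref{l:sep} in that ball gives $|q_k|\le C\eps_k$, with $C$ depending on the ball.

If $|q_k|/\eps_k\to\infty$, we conclude that $g=0$ on $B'$. Then $g$ is smooth up to $B'$ from each side by odd reflection, and (M1) and (M2) are immediate.

Now let $q_k=0$. Near a point $z$ as above, Lemma~\ref{l:sep} bounds $v_k^\pm$ in $C^{1,1/2}$ up to the free boundary. There the condition $|\nabla u^\pm|=\lambda_\pm$ reads $2\sigma\de_dw+|\nabla w|^2=0$. In the limit $\de_dv_\pm=0$ on $B'$ near $z$. This proves (M1).

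For $i<d$, since $q=0$,
\[
T_ue_i=2\de_iw\,\nabla w-|\nabla w|^2e_i+2\big(\de_i(\sigma u)e_d-\de_d(\sigma u)e_i\big),
\]
and the last bracket is divergence free. Set
\[
\mathcal Q(v)=\int_{B^+}\big(2\de_iv\,\nabla v\cdot\nabla\zeta-|\nabla v|^2\de_i\zeta\big).
\]
Test Definition~\ref{d:stat}(b) with $\zeta e_i$ and divide by $\eps_k^2$. By Lemma~\ref{l:comp}(ii) and $K_k=o(\eps_k^2)$,
\[
0=\sigma_+^2\mathcal Q(v_+)+\sigma_-^2\mathcal Q\big(v_-(x',-x_d)\big)
=(\sigma_+^2+\sigma_-^2)\mathcal Q(\bar v)+\frac{\sigma_+^2\sigma_-^2}{\sigma_+^2+\sigma_-^2}\mathcal Q(g).
\]
Since $\bar v$ is even and harmonic, $\mathcal Q(\bar v)=0$. Hence $\mathcal Q(g)=0$, which is (M2). \qed

\subsection{Proof of Theorem~\ref{t:decay}}
Suppose the theorem fails. After rotations we get a sequence satisfying \eqref{e:seq}, because $1/\eta>2$, for which the conclusion is false for every $\rho\in[1/k,1/4]$. It suffices to find a subsequence, two-plane solutions $H_k'$ and a constant $C_*$, which may depend on the sequence, such that
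\begin{equation}\label{e:goal}
\limsup_{k\to\infty}\ \eps_k^{-1}\|u_k-H_k'\|_{L^\infty(B_\rho)}\le C_*\rho^{3/2}\qquad\text{for all small }\rho .
\end{equation}
Indeed, a fixed small $\rho$ with $C_*\rho^{1/2}<\rho^\eta$ then gives a contradiction.

If $|q_k|/\eps_k$ is bounded, replace $H_k$ by the two-plane solution with slopes $\lambda_\pm$, and multiply $\eps_k$ by a constant. This only changes $C_*$. Otherwise pass to a subsequence along which $|q_k|/\eps_k\to\infty$. In both cases Lemmas~\ref{l:comp}, \ref{l:lin} and \ref{l:reg} apply.

Since $\bar v$ is even and harmonic and vanishes at $0$, we have $\bar v=\nu\cdot x'+O(|x|^2)$ for some $\nu\in\R^{d-1}$. Also $g=p|x_d|+O(|x|^{3/2})$. Therefore
\[
v_\pm(x)=\nu\cdot x'+p_\pm x_d+O(|x|^{3/2}),\qquad p_\pm=-\frac{\sigma_\mp^2\,p}{\sigma_+^2+\sigma_-^2}.
\]
Let $H_k'$ have direction $e_k'$ parallel to $(\eps_k\nu,1)$ and positive slope $\sigma'_{+,k}=\sigma_{+,k}(1+\eps_kp_+)$. Because $\sigma_+^2p_+=\sigma_-^2p_-$, its other slope is $\sigma'_{-,k}=\sigma_{-,k}(1+\eps_kp_-)+o(\eps_k)$. By Lemma~\ref{l:comp}(i),
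\[
|u_k-\sigma'_{\pm,k}\,x\cdot e_k'|\le\eps_k\big(C_*\rho^{3/2}+o(1)\big)\qquad\text{on }\overline{\Omega_{u_k}^\pm}\cap B_{2\rho}.
\]
This bounds $|u_k-H_k'|$ on both phases. Each zero of $u_k$ in $B_\rho$ lies on a vertical segment between a point of $\de\Omega_{u_k}^-$ and a point of $\de\Omega_{u_k}^+$ in $B_{2\rho}$. So $|x\cdot e_k'|$ obeys the same bound on the zero set, and \eqref{e:goal} follows. \qed

\section{Proof of the main results}\label{s:main}

\subsection{Proof of Theorems~\ref{t:eps} and \ref{t:main}}

\begin{proof}[Proof of Theorem~\ref{t:eps}]
Let $y\in\G_u\cap B_{3/4}$. Then $u_{y,1/4}$ is $C\eps$-close to $H$. We apply Theorem~\ref{t:decay} repeatedly, with $m/2$ in place of $m$. The condition on $K$ is preserved, since $\rho K\le(\rho^\eta\eps)^{1/\eta}$. Consecutive two-plane solutions differ by at most a constant times the current flatness. So, for $\eps_0$ small, they stay in $\PP_{m/2}$ and converge to some $H_y$, with
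\begin{equation}\label{e:rate}
\|u_{y,r}-H_y\|_{L^\infty(B_1)}\le C\eps r^\eta\quad(r\le\tfrac14),\qquad\|H_y-H\|_{L^\infty(B_1)}\le C\eps .
\end{equation}
Let $a_\pm(y)$ be the gradient of $H_y$ in $\{\pm H_y>0\}$. Comparing \eqref{e:rate} at two points $y,\tilde y$, at a scale comparable to their distance, we get
\begin{equation}\label{e:a}
|a_\pm(y)-a_\pm(\tilde y)|\le C\eps|y-\tilde y|^\eta,\qquad|a_\pm(y)-\sigma_\pm e_d|\le C\eps .
\end{equation}

Let $x\in\Omega_u^\pm\cap B_{1/2}$ and $\delta=\min\{\dist(x,\G_u),1/16\}>0$. If $\delta<1/16$, let $y\in\G_u$ be nearest to $x$. By \eqref{e:rate}, Lemma~\ref{l:sep} applies in $B_\delta(x)$ with $H_y(\cdot-y)$ and flatness $C\eps\delta^\eta$. It gives
\[
|\nabla u(x)-a_\pm(y)|\le C\eps\delta^\eta,\qquad[\nabla u]_{C^{0,\eta}(\Omega_u^\pm\cap B_{c\delta}(x))}\le C\eps .
\]
If $\delta=1/16$, the same holds with $H$ and $\sigma_\pm e_d$ in place of $H_y(\cdot-y)$ and $a_\pm(y)$. For two points at distance less than $c\delta$ use the second inequality. For the others use the first one and \eqref{e:a}. We conclude that
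\[
\|\nabla u-\sigma_\pm e_d\|_{C^{0,\eta}(\Omega_u^\pm\cap B_{1/2})}\le C\eps .
\]

In particular $\de_du\ge m/2$ in $\{u\ne0\}\cap Q$. So $u$ is nondecreasing in $x_d$, positive at the top of $Q$ and negative at the bottom. By the implicit function theorem, the level sets $\{u=\pm t\}$, for small $t>0$, are graphs whose gradients have $C^{0,\eta}$ norm at most $C\eps$. As $t\to0$ they converge to the graphs of the required functions $\phi_\pm$.

The boundary conditions follow by applying Lemma~\ref{l:blow} to the blow-ups. If $\phi_-<\phi_+$ somewhere, then $|\nabla u^+|=\lambda_+$ at some boundary point, and so $|\alpha-\lambda_+|\le C\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By \eqref{e:growth}, some blow-up at $x_0$ changes sign. By Lemma~\ref{l:blow}(ii) it is a two-plane solution. Along the corresponding radii, $u_{x_0,r_k}$ is $r_kK$-stationary. After a rotation, it satisfies the hypotheses of Theorem~\ref{t:eps} for large $k$.
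\end{proof}

\subsection{Proof of Corollaries~\ref{c:liou} and \ref{c:sheet}}

\begin{proof}[Proof of Corollary~\ref{c:liou}]
Translate so that $u(0)=0$. The function $W(0,r)$ is monotone and bounded, so the analysis of blow-ups applies also as $r\to\infty$. Thus $u_{0,R_k}$ converges to a two-plane solution along some sequence $R_k\to\infty$. Theorem~\ref{t:eps} shows that $\nabla u=\sigma_\pm e$ in $\Omega_u^\pm$. The form of $u$ follows, and the last claim is the boundary condition in that theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:sheet}]
Since $u\ge0$, we may take $\lambda_-=\lambda_+$. Suppose that $\pm e_d/2$ lie in different components of $\{u>0\}$, and change the sign of $u$ on the component containing $-e_d/2$. The new function is $L$-Lipschitz and has the same tensor $T_u$, so it is stationary. It is $C\eps_0$-close to $\alpha x_d$, and Theorem~\ref{t:eps} applies.
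\end{proof}

\appendix

\section{Proof of Lemma~\ref{l:sep}}\label{a:sep}

We use De Silva's theorem \cite[Theorem 1.1]{DS} in the following form. Let $v\ge0$ solve $\Delta v=f$ in $\{v>0\}\cap B_1$, with $f$ continuous, and $|\nabla v|=1$ on $\de\{v>0\}$ in the viscosity sense. Assume that $0\in\de\{v>0\}$, $|f|\le\tau$ and $(x_d-\tau)^+\le v\le(x_d+\tau)^+$, where $\tau$ is below a dimensional threshold. Then $\de\{v>0\}\cap B_{1/2}$ is a $C^{1,\gamma_0}$ graph with a universal bound, for some $\gamma_0>0$.

Take $e=e_d$. By interpolation with the Lipschitz bound, $\tau:=\|u-H(\cdot-z)\|_{L^\infty(B_{3/4})}+K$ is small when $\bar\eps$ is small. If $|z_d|\ge2c$, then $u\neq0$ in $B_{3c/2}$, and the claim is an interior elliptic estimate. If $|z_d|<2c$, we recenter at $(0,z_d)$ and rescale. So it suffices to treat $z=0$ and to prove the estimates in some ball of universal radius.

\emph{Step 1: the positive phase.} By Lemma~\ref{l:visc}, $u^+$ is a viscosity solution. On $\overline{\Omega_u^+}$ we have $|u-\alpha x_d|\le C\tau$ and $x_d\ge-C\tau$. For a large constant $A$, consider
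\[
\varphi_\pm=\alpha x_d\pm A\tau\big(d\,x_d^2-|x'|^2-(d+1)x_d\big).
\]
We have $\pm\Delta\varphi_\pm>K$, and the bracket is at most $-1/8$ on $\de B_{1/2}\cap\overline{\Omega_u^+}$. Hence, on $\overline{\Omega_u^+\cap B_{1/2}}$, the minimum of $u-\varphi_+$ and the maximum of $u-\varphi_-$ are attained on $\de\Omega_u^+\cap B_{1/2}$. Since $\varphi_\pm$ increase in $x_d$, adding constants to them gives admissible test functions from below and from above. So $|\alpha-\lambda_+|\le C\tau$.

De Silva's theorem now applies to $u^+/\lambda_+$. In a smaller ball, $\Omega_u^+$ is a $C^{1,\gamma_0}$ epigraph. By Schauder estimates, $u^+$ is bounded in $C^{1,\gamma_0}$ up to the boundary, where $|\nabla u^+|=\lambda_+$.

\emph{Step 2: the negative phase.} Write $T_u=T^++T^-$, where
\[
T^\pm=2\nabla u^\pm\otimes\nabla u^\pm-\big(|\nabla u^\pm|^2+\lambda_\pm^2\one_{\Omega_u^\pm}\big)\mathrm{Id}.
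\]
By Step 1 and the divergence theorem, $\dv T^+=2f\nabla u^+$ in the smaller ball. Hence the nonnegative function $u^-$ is $CK$-stationary there, for the functional with both weights equal to $\lambda_-$. For that functional, $\theta_0=\lambda_-^2|B_1|$.

As $\tau\to0$, the function $u^-$ approaches $\beta x_d^-$ uniformly and in $H^1_{\rm loc}$, and $\Omega_u^-$ approaches a half-space. So the Weiss energy of $u^-$, at a fixed radius and at any point of $\de\Omega_u^-$ near the origin, approaches $\frac12\lambda_-^2|B_1|$. By \eqref{e:weiss}, $\G_{u^-}$ is empty in a ball of universal radius. Lemma~\ref{l:visc} and Step 1 therefore apply to $u^-$ as well.

\emph{Step 3: linear estimates.} We treat $u^+$; the argument for $u^-$ is the same. By interpolation, $\nabla u^+$ is uniformly close to $\alpha e_d$. So the hodograph function $\psi$, defined by
\[
u\big(x',t+\psi(x',t)\big)=\alpha t\qquad(t\ge0),
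\]
exists in a half-ball $B_{2r}^+$ of universal radius. It has small gradient and bounded $C^{1,\gamma_0}$ norm. Since $|u-\alpha x_d|\le C|u-H|$ in $\Omega_u^+$, we have $\|\psi\|_{L^2}\le C\eps$. With $\mathcal A(P)=\nabla_P\big(|P|^2/(1+P_d)\big)$, the equations for $u^+$ become
\[
|\dv\mathcal A(\nabla\psi)|\le CK\ \text{ in }\{t>0\},\qquad
\mathcal A_d(\nabla\psi)=1-\frac{\lambda_+^2}{\alpha^2}=\frac q{\alpha^2}\ \text{ on }\{t=0\}.
\]
Here $\mathcal A(0)=0$ and $D\mathcal A(0)=2\,\mathrm{Id}$. Apply Schauder estimates to this conormal problem, and then $L^s$ estimates to the tangential difference quotients, with $s=2d$. This gives
\[
\|\psi\|_{C^{1,1/2}(B_r^+)}\le C\|\psi\|_{W^{2,2d}(B_r^+)}\le C\big(\eps+|q|\big).
\]
By the boundary condition and interpolation, for every $\kappa>0$,
\[
|q|\le C|\nabla\psi(0)|\le\kappa\|\psi\|_{C^{1,1/2}(B_r^+)}+C_\kappa\eps .
\]
Choosing $\kappa$ small, we get $|q|+\|\psi\|_{C^{1,1/2}(B_r^+)}\le C\eps$. Returning to the original variables proves the lemma. \qed

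\section{Proof of Lemma~\ref{l:reg}}\label{a:lin}

For $C^1$ two-valued harmonic functions, the exponent $3/2$ is due to Simon and Wickramasekera \cite{SW}. Here $C^1$ regularity has to be proved first. Step 5 adapts an argument of Athanasopoulos, Caffarelli and Salsa \cite{ACS}.

We may assume $g\not\equiv0$. Let $\Pi=\{x_d=0\}$, and let $\Gamma$ be the boundary of $\{g>0\}\cap\Pi$ relative to $\Pi$.

\emph{Step 1: frequency and compactness.} Since $g$ is continuous and harmonic where it is nonzero, $|g|$ is subharmonic and $\int\nabla g\cdot\nabla(\varphi g)=0$ for every test function $\varphi$. The identity in (M2) also holds for $i=d$ and odd $\zeta$. Indeed, integrating by parts in $\{|x_d|>t\}$ leaves a boundary term bounded by $Ct\int_{\{x_d=t\}}|\nabla g|^2$, which tends to zero along a sequence $t\to0$.

These identities imply, as usual, that for $y\in\Pi$ Almgren's frequency
\[
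N(y,r)=\frac{r\int_{B_r(y)}|\nabla g|^2}{\int_{\de B_r(y)}g^2}
\]
is nondecreasing in $r$, and that it is constant only for homogeneous functions. If $g(y)=0$, H\"older continuity with all exponents gives $N(y,0^+)\ge1$. So $g$ grows at most linearly away from $\Pi\cap\{g=0\}$, and interior estimates give
\[
\|\nabla g\|_{L^\infty(B_{r})}\le C_r\|g\|_{L^2(B_1)}\qquad(r<1)
\]
for every $g\in\M$ defined in $B_1$. Bounded sequences in $\M$ therefore have subsequences converging locally uniformly and strongly in $H^1_{\rm loc}$, with limit in $\M$.

\emph{Step 2: a one-homogeneous $g\in\M$ is a multiple of $|x_d|$.} On the upper hemisphere, $g$ and $x_d$ solve the same eigenvalue equation. Green's formula shows that the integral of $g$ over the equator is zero. As $g\ge0$ there, $g$ vanishes on $\Pi$, and the claim follows.

\emph{Step 3: if $g\in\M$, $g(0)=0$, and $g$ is close enough to $|x_d|$ or to $-|x_d|$ in $L^\infty(B_1)$, then $g=0$ on $\Pi\cap B_{1/8}$.} Suppose that $g(z)>0$ for some $z\in\Pi\cap B_{1/8}$.

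If $g$ is close to $-|x_d|$, consider $g-|x'-z'|^2+(d-1)x_d^2$ in $B_{1/(2d)}(z)$. It is harmonic outside $\Pi\cap\{g=0\}$, nonpositive on that set, and negative on the sphere. It is positive at $z$, which contradicts the maximum principle.

If $g$ is close to $|x_d|$, compare it with the harmonic function in the upper half of $B_{3/4}$ that vanishes on $\Pi$ and equals $g$ on the sphere. Since $g\ge0$ on $\Pi$, this gives $g\ge|x_d|/2$ in $B_{1/2}$. Let $y$ be a point of $\Pi\cap\{g=0\}$ nearest to $z$; then $|y|<1/4$ and $N(y,0^+)=1$. By Steps 1 and 2, a limit of $g(y+r\,\cdot)/r$ is $p|x_d|$ with $p\ge1/2$. But $g$ is harmonic in $B_{|z-y|}(z)$, so this limit is harmonic in the half-space $\{x\cdot(z-y)>0\}$. This is a contradiction.

\emph{Step 4: $C^1$ regularity.} There is $\eta_0=\eta_0(d)>0$ such that $N(y,0^+)\ge1+\eta_0$ at every $y\in\Gamma$. Otherwise, after translating and rescaling, we find $g_k\in\M$ with $0\in\Gamma_k$, $\int_{\de B_1}g_k^2=1$ and $N_k(0,1)\to1$. By Step 1, a subsequence converges to a nonzero one-homogeneous element of $\M$. Steps 2 and 3 then contradict $0\in\Gamma_k$.

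Thus $|g|\le C\dist(\cdot,\Gamma)^{1+\eta_0}$ locally. In a ball centered on $\Pi$ and disjoint from $\Gamma$, the restriction of $g$ to the upper half extends harmonically by even or odd reflection. It follows that every $g\in\M$ is $C^1$ up to $\Pi$ from each side.

\emph{Step 5: conclusion.} If $0\notin\Gamma$, then $g$ vanishes on $\Pi$ near $0$, and odd reflection gives the lemma. If $0\in\Gamma$, let $\kappa=N(0,0^+)>1$. It suffices to show that $\kappa\ge3/2$, for then $|g|\le C|x|^{3/2}$.

Suppose $\kappa<3/2$. By Step 1, a normalized blow-up $g_0\in\M$ is nonzero and $\kappa$-homogeneous. For $e\in\Pi$, the derivative $V=\de_eg_0$ is continuous by Step 4. It vanishes on $\Pi\cap\{g_0=0\}$, since $g_0\ge0$ on $\Pi$. So $V$ is harmonic where it is nonzero, and it is homogeneous of degree $\kappa-1<1$.

If $V$ changed sign, some combination $V^+-cV^-$ with $c>0$ would have zero mean on the sphere and Rayleigh quotient less than $d-1$. This is impossible. Hence every $\de_eg_0$ has constant sign.

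The kernel of the linear map $\Pi\ni e\mapsto\de_eg_0$ then has codimension at most one. Otherwise some path of directions from $e$ to $-e$ would avoid the kernel, and the sign could not change along it. So $g_0$ depends only on $x_d$ and on one tangential variable. It is a homogeneous harmonic function in a half-plane, with a Dirichlet or a Neumann condition on each boundary ray. This forces $2\kappa$ to be an integer, contrary to $1<\kappa<3/2$. \qed

\end{document}
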